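\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\KM}{\textsc{$k$-Median}\xspace}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\dmax}{d_{\max}}
\newcommand{\tmax}{t_{\max}}

\title{Beating $1+2/e$ for \KM in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the original \KM problem any input point may serve as a center, while in the \emph{supplier version} the centers must come from a given set. The polynomial-time approximation threshold of the supplier version was recently shown to be $1+2/e$, and no better ratio is known for the original problem. Anand and Lee separated the two versions for parameterized algorithms and left the polynomial-time question open.

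We answer it by giving a randomized polynomial-time $(1+2/e-\sigma)$-approximation for the original \KM, where $\sigma>0$ is an absolute constant. The algorithm combines two roundings of the standard LP.
\begin{enumerate}
\item The first beats $1+2/e$ for every client that has a large fractional opening within about three times its LP cost. It does so by occasionally opening centers at clients.
\item The second beats $1+2/e$ for every other client and loses almost nothing on the rest. It also works in the supplier version, so it shows where that threshold can be attained.
\end{enumerate}
\end{abstract}

\section{Introduction}

An instance of \KM consists of a set $J$ of clients and a set $F$ of candidate centers in a finite (semi-)metric space, together with an integer $k$. We want a set $S\subseteq F$ of at most $k$ centers minimizing $\cost(S)=\sum_{j\in J}d(j,S)$. The \emph{original version} has $F=J$. Following Anand and Lee~\cite{AL24}, we call the problem with arbitrary $F$ the \emph{supplier version}.

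The supplier version is now well understood. LP rounding~\cite{CGTS}, primal-dual and greedy methods~\cite{JV,JMMSV}, local search~\cite{Arya} and pseudo-approximation~\cite{LS} led to the ratio $2+\eps$~\cite{CGLSS,BGH1}, and then to ratios below $2$~\cite{Buhai,BGH2}. A recent manuscript of OpenAI~\cite{OAI} achieves $1+2/e+\eps\approx1.736$. This matches the NP-hardness that follows from \textsc{Maximum $k$-Coverage}~\cite{Feige,GK,JMMSV}.

That hardness proof forbids centers at the clients, and it gives only $1+1/e$ for the original version. Anand and Lee~\cite{AL24} improved this bound to $1.416$ under the Unique Games Conjecture, a proof of which has since been announced~\cite{UGT}. They asked whether the original version is strictly easier to approximate, as \textsc{$k$-Center} is strictly easier than \textsc{$k$-Supplier}. They gave a $1.546$-approximation in time $f(k)n^{O(1)}$, which is below the conditional parameterized threshold $1+2/e$ of the supplier version~\cite{CGKLL}. For polynomial time, they observed that a separation needs a ratio below $1+2/e$. To our knowledge, no polynomial-time algorithm for the original version has done better than the best supplier algorithm. Our main result provides one.

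\begin{theorem}\label{thm:main}
There are an absolute constant $\sigma>0$ and a randomized polynomial-time algorithm that, on every \KM instance with $J\subseteq F$, opens at most $k$ centers and with high probability has cost at most $(1+2/e-\sigma)\OPT$.
\end{theorem}

\begin{corollary}
Unless $\mathbf{NP}\subseteq\mathbf{BPP}$, the approximation threshold of the original \KM for randomized polynomial-time algorithms is strictly smaller than that of the supplier version.
\end{corollary}

The constant $\sigma$ is effective but extremely small, and we have not tried to optimize it. The theorem shows that the two thresholds differ. It does not determine the smaller one.

\subsection{Overview}

Fix a fractional solution and a client whose LP cost is $1$. In the hard instances of the supplier version, the client sees one unit of opening at distance $1$ and a huge amount at distance $3$. Independent rounding misses the near unit with probability $1/e$, which gives the cost $1+2/e$. We call a client \emph{crowded} if there are at least $20$ units of opening within distance slightly more than $3$. We round the LP in two ways and keep the better result.

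\paragraph{Crowded clients.}
A crowded client almost surely finds a center at distance about $3$, so we only need to improve on independent rounding at shorter distances. We pack the opening into \emph{bundles} of mass $1/4$, each lying close to a \emph{leader}, which may be a client. Each bundle is collapsed to one point. With a small probability $\pi$ this point is the leader, and otherwise it is a random member.

Moving mass to leaders costs $O(\pi)$. On the other hand, a nearby bundle that holds mass $q$ near the client helps in two ways. Collapsing it makes its openings mutually exclusive, which gains about $q^2/2$, and its leader gains about $\pi/4$. The sum is at least $q\sqrt{\pi/2}$ whatever $q$ is. Because the client is itself a possible leader, such bundles hold a constant amount of mass. The total gain is thus $\Omega(\sqrt\pi)$, which exceeds the loss.

Opening a leader with constant probability is the idea of Anand and Lee~\cite{AL24}, who guess one leader for each optimal cluster. Our bundles replace this guessing. The collapsed solution is rounded as in Charikar and Li~\cite{CL}.

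\paragraph{Uncrowded clients.}
Here we use the iterative rounding of Byrka et al.~\cite{BGH1}, with the distance-dependent deletion rule and the potential function of~\cite{OAI}. We follow the presentation of Hajiaghayi, Mahdian and Mirrokni~\cite{HMM}. Opening a center deletes some nearby fractional openings. If a client is not crowded, its openings have few possible deleters, so the deletion probabilities are large.

The rule of~\cite{OAI} is tuned so that large deletion probabilities can be exactly as bad as small ones. We therefore perturb the rule by $\delta$ during an initial time interval of length $\delta$. This gains $\Omega(\delta^2)$ for uncrowded clients and costs only $O(\delta^3)$ for any client. The analysis needs a form of the comparison inequality of~\cite{OAI} that is stable under this perturbation. We give a direct proof, which also covers the unperturbed case.

To control the number of centers we split large moves and bias the rates, following Byrka et al.~\cite{BGH2}. That paper also takes the better of an iterative and a Charikar--Li rounding, in order to go below $2$ in the supplier version. It divides clients by the spread of their distances, while we divide them by crowding.

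\paragraph{Discussion and Future Work.}
The threshold of the original version now lies between $1.416$ and $1+2/e-\sigma$. The calculation of~\cite{AL24}, applied to the complete $3$-uniform hypergraph, shows that rounding the standard LP cannot beat about $1.546$. It would be interesting to reach that value in polynomial time. A substantial improvement will probably need a single rounding that uses leaders throughout, since our two roundings can only be mixed with very unequal weights.

\section{Approximation algorithm}\label{sec:main}

This section derives Theorem~\ref{thm:main} from two rounding theorems, which are proved in Sections~\ref{sec:crowded} and~\ref{sec:uncrowded}. Throughout, $\alpha:=1+2/e$, and $B(u,r)$ is the closed ball of radius $r$ around $u$.

The standard LP minimizes $\sum_{i,j}d(i,j)x_{ij}$ subject to $\sum_ix_{ij}=1$, $0\le x_{ij}\le y_i\le1$ and $\sum_iy_i\le k$. For an integer $\Delta$ let $g=1/\Delta$. A \emph{$\Delta$-grid solution} is a multiset of \emph{copies} of candidates, each of mass $g$, with total mass in $[1,k+3g]$. Let $\vol_u(r)$ be the mass in $B(u,r)$. Let $F_j$ consist of the $\Delta$ copies nearest to $j$, and put
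\[
C_j=g\sum_{i\in F_j}d(i,j)=\int_0^\infty(1-\vol_j(r))_+\,dr .
\]

We use two known results. Both hold in the supplier version.

\begin{theorem}[{\cite[Theorem 3.1]{OAI}; see also~\cite{BGH2}}]\label{thm:grid}
For every $\eps>0$ and every sufficiently large even constant $\Delta$, a feasible LP solution can be converted in expected polynomial time into a random $\Delta$-grid solution with $\E[C_j]\le(1+\eps)\sum_id(i,j)x_{ij}$ for every client $j$.
\end{theorem}

The next statement combines the two steps of the reduction of Li and Svensson: passing to a sparse instance, and removing the extra centers there.

\begin{theorem}[{\cite[Section 2]{LS}}]\label{thm:ls}
For all constants $c,\eps>0$ one can compute in polynomial time a list of subsets of $F$, one of which, $F'$, has the following properties. It contains an optimal solution. Moreover, any $S'\subseteq F'$ with $|S'|\le k+c$ can be converted in polynomial time into a set of at most $k$ centers of cost at most $(1+\eps)\max\{\cost(S'),\OPT\}$.
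\end{theorem}

\begin{definition}
Let $\eta=5\cdot10^{-5}$ and $M=20$. A client $j$ is \emph{crowded} in a grid solution if $\vol_j((3+\eta)C_j)\ge M$.
\end{definition}

\begin{theorem}\label{thm:crowded}
Suppose that $J\subseteq F$ and that $4$ divides $\Delta$. A $\Delta$-grid solution can be rounded in polynomial time to a random $S\subseteq F$ such that $\Pr[|S|>k]\le3g$ and
\[
\E[d(j,S)]\le\begin{cases}(\alpha-\eta)C_j&\text{if $j$ is crowded,}\\117\,C_j&\text{for every $j$.}\end{cases}
\]
\end{theorem}

\begin{theorem}\label{thm:uncrowded}
There is an absolute constant $K$ such that the following holds for all sufficiently small rational $\delta,\eps>0$ and every constant $\Delta\ge1/\eps$. For some $c=c(\delta,\eps,\Delta)$, a $\Delta$-grid solution can be rounded in polynomial time to a random set $S$ of its copies such that $\Pr[|S|>k+c]\le\eps$ and, for every client $j$,
\[
\E[d(j,S)]\le\Big(\alpha+K\delta^3+8\eps-\frac{\eta\delta^2}{16M}\cdot\mathbf 1[\text{$j$ is not crowded}]\Big)C_j .
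\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\gamma=\eta\delta^2/(16M)$ and $\theta=\gamma/500$. Since $\theta\eta$ is a constant multiple of $\delta^2$, we can fix $\delta$ with $K\delta^3\le\theta\eta/4$. Let $\sigma=\theta\eta/4$. Take $\eps$ much smaller than $\sigma$, take a large multiple $\Delta$ of $4$ with $3g\le\eps$, and let $c$ be given by Theorem~\ref{thm:uncrowded}.

For each set $F'$ in the list of Theorem~\ref{thm:ls}, solve the LP with candidates $F'$ and apply Theorem~\ref{thm:grid}. Round the grid solution to $S_1\subseteq F$ by Theorem~\ref{thm:crowded} and to $S_2\subseteq F'$ by Theorem~\ref{thm:uncrowded}. Combine the two guarantees with weights $\theta$ and $1-\theta$. The coefficient of $C_j$ is at most $\alpha+K\delta^3+8\eps-\theta\eta$ for a crowded client. For any other client it is at most $\alpha+K\delta^3+8\eps-(1-\theta)\gamma+117\theta$. Both are at most $\alpha-2\sigma$.

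Repeat each rounding until $|S_1|\le k$ and $|S_2|\le k+c$. This multiplies the expected costs by at most $1/(1-\eps)$. For the good set $F'$ the LP value is at most $\OPT$, so
\[
\E\big[\min\{\cost(S_1),\cost(S_2)\}\big]\le\frac{1+\eps}{1-\eps}\,(\alpha-2\sigma)\OPT .
\]
By Markov's inequality, with probability at least $\eps/2$ the minimum is at most $1+\eps$ times this bound. Reduce $S_2$ to at most $k$ centers by Theorem~\ref{thm:ls} and keep the better of the result and $S_1$. Note that $S_1$ may contain points outside $F'$, but it needs no reduction. The best solution over all $F'$ and polynomially many repetitions costs at most $(\alpha-\sigma)\OPT$ with high probability.
\end{proof}

\section{Rounding for crowded clients}\label{sec:crowded}

In this section we prove Theorem~\ref{thm:crowded}.

\subsection{Algorithm}

Let $\rad(u)$ be the least $r$ with $\vol_u(r)\ge1/2$. This function is $1$-Lipschitz, and $\rad(j)\le2C_j$. Call a candidate $c\in F$ \emph{regular} if $\rad(h)\ge\rad(c)/2$ for every copy $h\in B(c,\rad(c))$. Let $\pi=10^{-4}$.

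\begin{enumerate}
\item Process the regular candidates in nondecreasing order of $\rad$. While the ball $B(c,\rad(c))$ of the current candidate contains $\Delta/4$ unbundled copies, make them a \emph{bundle} with \emph{leader} $c$.
\item Independently replace each bundle by one \emph{atom} of mass $1/4$. Place it at the leader with probability $\pi$, and at a uniformly random member otherwise. Each unbundled copy is an atom of mass $g$.
\item Round the atoms by Lemma~\ref{lem:cl}.
\end{enumerate}

Define $\vol'$ and $C'_j$ from the atoms as $\vol$ and $C_j$ were defined from the copies. Let $R'_j$ be the least $r$ with $\vol'_j(r)\ge1$. The following lemma is a variant of the rounding of Charikar and Li~\cite{CL}.

\begin{lemma}\label{lem:cl}
One can sample a set $S$ of atoms in polynomial time such that:
\begin{enumerate}
\item[(a)] $|S|$ is the total mass rounded up or down, and its mean is the total mass;
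\item[(b)] $\Pr[S\cap W=\emptyset]\le\prod_{i\in W}(1-\mathrm{mass}(i))$ for every set $W$ of atoms;
\item[(c)] $\E[d(j,S)]\le9C'_j$, and always $d(j,S)\le29R'_j$, for every client $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scan the clients in nondecreasing order of $C'_j$. Make $j$ a representative unless an earlier representative is within distance $4C'_j$. For a representative $\ell$, let $L_\ell$ be the distance to the nearest other one, or $\infty$ if there is none. Let $U_\ell$ be the set of atoms at distance less than $L_\ell/2$ from $\ell$. These sets are disjoint. Each has mass at least $1/2$, since $L_\ell>4C'_\ell$. Match the representatives by repeatedly pairing the closest two unmatched ones.

Consider the laminar family consisting of the balls $B(\ell,r)$ with $r<L_\ell/2$, the unions $U_\ell\cup U_{\ell'}$ of matched pairs, and the set of all atoms. Apply dependent rounding~\cite{Sri}: take two fractional atoms in a minimal member that has at least two, and shift mass between them, with mean zero, until one is integral. Round the last fractional atom on its own. This preserves marginals and rounds the mass of every member up or down. Each product in (b) is a supermartingale. This gives (a) and (b).

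Let $\ell'$ be the representative nearest to $\ell$. One of $\ell,\ell'$ is matched at distance at most $L_\ell$, and that pair has an open atom. Hence $d(\ell,S)\le\frac52L_\ell$. For $r<L_\ell/2$ we have $\Pr[d(\ell,S)>r]=(1-\vol'_\ell(r))_+$. As this probability is nonincreasing in $r$, we get $\E[d(\ell,S)]\le5C'_\ell$. Also $d(\ell,S)\le R'_\ell$ if $R'_\ell<L_\ell/2$, and $d(\ell,S)\le5R'_\ell$ otherwise.

Every client $j$ has a representative $\ell$ with $C'_\ell\le C'_j$ and $d(j,\ell)\le4C'_j\le4R'_j$. Then $R'_\ell\le5R'_j$, and (c) follows.
\end{proof}

\subsection{Analysis}

Part (a) gives $\Pr[|S|>k]\le3g$. A copy $h$ in a bundle with leader $c$ moves by at most
\begin{equation}\label{eq:move}
2\,\rad(c)\le4\,\rad(h)\le4\big(d(h,j)+2C_j\big)\qquad\text{for every client }j.
\end{equation}
Averaging over $F_j$ gives $C'_j\le13C_j$, so $\E[d(j,S)]\le117C_j$. It remains to treat crowded clients with $C_j>0$. The next lemma is the only place where we use $J\subseteq F$.

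\begin{lemma}\label{lem:leaders}
For every client $j$, the ball $B(j,2\,\rad(j))$ contains copies of total mass at least $1/4$ that belong to bundles whose leaders are also in this ball.
\end{lemma}

\begin{proof}
Let $c\in F$ minimize $d(j,c)+2\,\rad(c)$. Since $j\in F$, the minimum is at most $2\,\rad(j)$. For a copy $h\in B(c,\rad(c))$, minimality gives $2\,\rad(h)\ge2\,\rad(c)-d(c,h)\ge\rad(c)$. So $c$ is regular.

After $c$ is processed, mass at least $1/4$ of $B(c,\rad(c))$ lies in bundles whose leaders $c'$ have $\rad(c')\le\rad(c)$. These copies and their leaders are within distance $d(j,c)+\rad(c)+\rad(c')\le2\,\rad(j)$ of $j$.
\end{proof}

\begin{lemma}\label{lem:tail}
For all $r\ge0$,
$\ \Pr[d(j,S)>r]\le\exp\big(-(1-\pi)\vol_j(r)-\sqrt{\pi/32}\cdot\mathbf 1[r\ge2\,\rad(j)]\big)$.
\end{lemma}

\begin{proof}
For a bundle $U$, let $q_U\le1/4$ be the mass of its copies in $B(j,r)$. The expected mass that its atom places in the ball is
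\[
u_U=(1-\pi)q_U+\tfrac\pi4\cdot\mathbf 1[\text{the leader of $U$ is in }B(j,r)] .
\]
By Lemma~\ref{lem:cl}(b) and independence, the probability is at most $\prod_U(1-u_U)$ times a factor $1-g$ for each unbundled copy in the ball. Always $1-u_U\le e^{-(1-\pi)q_U}$. If the leader is in the ball, then $u_U\ge q_U$, and
\[
1-u_U\le e^{-u_U-u_U^2/2}\le\exp\big(-(1-\pi)q_U-\tfrac\pi4-\tfrac12q_U^2\big)\le\exp\big(-(1-\pi)q_U-q_U\sqrt{\pi/2}\big).
\]
Now apply Lemma~\ref{lem:leaders}.
\end{proof}

Let $j$ be crowded, and scale distances so that $C_j=1$. Write $f(r)=\min\{1,\vol_j(r)\}$, so that $\int_0^\infty(1-f)=1$. Lemma~\ref{lem:tail} gives $\int_0^3\Pr[d(j,S)>r]\,dr\le e^\pi I$, where
\[
I=\int_0^3\exp\big(-f(r)-\sqrt{\pi/32}\cdot\mathbf 1[r\ge2\,\rad(j)]\big)\,dr .
\]
The chord bound $e^{-u}\le1/e+(1-1/e)(1-u)$ on $[0,1]$ shows that $\int_0^3e^{-f}\le\alpha$. We improve on this in two cases.
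\begin{itemize}
\item If $\rad(j)\le5/4$, the interval $[5/2,3]$ saves at least $\frac1{2e}(1-e^{-\sqrt{\pi/32}})>3.24\cdot10^{-4}$.
\item If $\rad(j)>5/4$, then $f<1/2$ on $[0,5/4]$ and $\int_0^{5/4}f\ge1/4$. By concavity, the slack in the chord bound is at least $0.15u$ for $u\le1/2$. This saves at least $0.037$.
\end{itemize}
In both cases $e^\pi I\le\alpha-1.5\cdot10^{-4}=\alpha-3\eta$.

The radii in $[3,3+\eta]$ contribute at most $\eta$. Since $j$ is crowded, $F_j\subseteq B(j,4)$. Hence $R'_j\le28$ by~\eqref{eq:move}, and $d(j,S)\le812$ always. By Lemma~\ref{lem:tail}, the radii above $3+\eta$ contribute at most $812e^{-(1-\pi)M}<\eta$. Altogether $\E[d(j,S)]\le\alpha-\eta$, which proves Theorem~\ref{thm:crowded}.

\section{Rounding for uncrowded clients}\label{sec:uncrowded}

In this section we prove Theorem~\ref{thm:uncrowded}. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:drift} reduces its analysis to an inequality about finite configurations (Lemma~\ref{lem:compare}) and deduces the theorem. Sections~\ref{sec:dist} and~\ref{sec:final} prove the inequality.

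\subsection{Algorithm}\label{sec:alg}

The algorithm runs in continuous time $t$. As in~\cite{OAI,HMM}, put $v=e^{-t}$ and
\[
A(v)=3-2\int_0^1e^{-uv}du,\qquad p=\tfrac12A'(v)=\int_0^1ue^{-uv}du,\qquad m=A(v)-1-vA'(v).
\]
Then $A(1)=\alpha$, $\ 1-2/e\le p\le1/2$, $\ m\ge0$ and $m+2p\le1$. Moreover,
\begin{equation}\label{eq:ode}
(1+v)A(v)+vA'(v)=1+3v .
\end{equation}
We use rational constants $\tmax$ (large), $H$ (large) and $\xi>1$ (close to $1$), chosen in this order after $\delta,\eps,\Delta$. On $[0,\tmax]$ we fix a rational step function $\hat p$ with constantly many steps such that
\[
\delta\le\hat p-p\le2\delta\quad\text{for }t<\delta,\qquad\qquad0\le p-\hat p\le\eps\quad\text{for }t\ge\delta .
\]
In particular $0<\hat p\le1/2$.

Initially all copies are \emph{live} and $S=\emptyset$. Let $Y$ be the live mass, and suppose $Y\ge1$. For each live $i$, let $r_i>0$ be the least radius for which the numbers
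\[
q_{hi}=\min\Big\{1,\ \frac{(1-d(h,i)/r_i)_+}{\hat p}\Big\}\qquad\text{satisfy}\qquad g\sum_{h\text{ live}}q_{hi}=1 .
\]
There is one exception. If the live mass $z$ at distance $0$ from $i$ is at least $1$, put $r_i=0$, let $q_{hi}=1/z$ for those copies, and let $q_{hi}=0$ for all others. In both cases
\begin{equation}\label{eq:kernel}
q_{hi}>0\ \Rightarrow\ d(h,i)\le r_i(1-\hat pq_{hi}),\qquad\quad q_{hi}<1\ \Rightarrow\ d(h,i)\ge r_i(1-\hat pq_{hi}).
\end{equation}

Let $o_h=g\sum_iq_{hi}$. A live copy $h$ is \emph{light} if $o_h\le H^2$ and \emph{heavy} otherwise. It makes the following moves, each of which adds $h$ to $S$. A copy stays live until it is deleted, even if it is already open.
\begin{itemize}
\item A light $h$ makes a \emph{primary} move at rate $g$. It deletes each live $i$ independently with probability $q_{hi}$.
\item A heavy $h$ makes a \emph{primary} move at rate $g$ that deletes nothing. With $N_h=o_h/H>H$, it also makes a \emph{secondary} move at rate $(1+2/H)gN_h$. This deletes each live $i$ independently with probability $q_{hi}/N_h$.
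\end{itemize}
We then \emph{bias} these rates: the rate at which a move deletes exactly the set $W$ is multiplied by $\xi^{|W|-\Delta}$. The deletions of a biased move are still independent, so it is easy to sample.

The process ends in one of two ways.
\begin{itemize}
\item If $Y$ drops below $1$, it \emph{stops early}. We then open at most one more live copy, choosing each with probability $g$.
\item Otherwise it ends at time $\tmax$. Call $j$ \emph{intact} if all of $F_j$ is live. Scan the intact clients in nondecreasing order of $\max_{i\in F_j}d(i,j)$. Whenever $F_j$ is disjoint from the sets selected so far, select it and open one of its copies.
\end{itemize}
The rates are rational, have polynomially bounded sum, and change only at moves and at the steps of $\hat p$. So the process can be simulated in polynomial time up to an exponentially small statistical error. This only adds to the failure probability in Theorem~\ref{thm:main}, and we ignore it.

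\begin{lemma}\label{lem:count}
There is a constant $c$ with $\Pr[|S|>k+c]\le\eps$.
\end{lemma}

\begin{proof}
Let $X$ be $Y$ plus the number of moves so far. Initially $X\le k+3g$, and at the end $|S|\le X+1$. A move that deletes $W$ changes $X$ by $1-g|W|$. Since $g\sum_ho_h=Y$, the drift of $X$ under the unbiased rates is
\[
g\sum_{h\text{ heavy}}\big((1+2/H)N_h-2o_h/H\big)\le0 .
\]
Under the biased rates, the drift of $\xi^{\Delta X}$ is $\xi^{\Delta X}$ times the sum over moves and sets $W$ of the unbiased rate times $1-\xi^{|W|-\Delta}$. We have $1-\xi^{|W|-\Delta}\le(\Delta\ln\xi)(1-g|W|)$, so this drift is nonpositive. Markov's inequality for the supermartingale $\xi^{\Delta X}$ gives the claim.
\end{proof}

\subsection{Analysis: reduction to a factor-revealing inequality}\label{sec:drift}

Fix a client $j$. Write $d_i=d(i,j)$, $C=C_j$ and $\dmax=\max_{i\in F_j}d_i\le\Delta C$. Let $b=\min\{5\dmax,d(j,S)\}$.

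While $j$ is intact, $r_i\le2\dmax/(1-\hat p)\le4\dmax$ for all $i\in F_j$. So the first deletion in $F_j$ opens a center within $5\dmax$ of $j$, and from then on $b=d(j,S)$. If $j$ is still intact at time $\tmax$, the last step opens a center within $3\dmax$. In all cases the final cost of $j$ is at most $b$.

We follow a set $T\subseteq F_j$ of live \emph{tracked} copies, initially $F_j$. Put
\[
y=g|T|,\qquad V=g\sum_{i\in T}d_i,\qquad a=1+m+2py,\qquad\phi=aV+(1-y)b .
\]
Note that $a=A(v)+A'(v)(y-v)\le2$, and that $\phi=\alpha C$ at time $0$. Deleted copies leave $T$. In addition, when a tracked copy $h$ makes a primary move, we remove from $T$ every $i$ with $ad_i\ge d_h$.

The drift of $\phi$ is described by the following objects.

\begin{definition}
A \emph{configuration} consists of a finite index set with the uniform distribution, numbers $D_i,R_i\ge0$ with $\E_iD_i=1$, and numbers $q_{hi},s_i\in[0,1]$. It is \emph{$p$-admissible} if $R_i(1-pq_{hi})\le D_i+D_h$ whenever $q_{hi}<1$. Put $L_i=D_i+1$, $\ \rho_i=\E_hq_{hi}$, $\ \Gamma_i=L_i-(1-\rho_i)R_i$, and
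\[
G_i(p,m,x)=(1-ps_i)\Gamma_i-\rho_i\big(mD_i+(1-\tfrac{s_i}2)xL_i\big)+\E_h\big[(1-q_{hi})(D_h-(1+m+x)D_i)_+\big].
\]
\end{definition}

Admissibility implies $(1-q_{hi})R_i\le D_i+D_h$, and hence $\Gamma_i\ge0$. So $G_i$ is nonincreasing in both $p$ and $x$.

When $V>0$, the current state defines a configuration on $T$. Let $\bar d=V/y$, $D_i=d_i/\bar d$ and $R_i=r_i/\bar d$. We have $g\sum_{h\notin T}q_{hi}=1-y\rho_i$, and we define $s_i$ by
\[
g\sum_{h\notin T}q_{hi}^2=s_i(1-y\rho_i),
\]
with $s_i=0$ if $y\rho_i=1$. This configuration is $\hat p$-admissible by~\eqref{eq:kernel} and the triangle inequality. The next calculation follows~\cite{OAI,HMM}, with the additions needed for heavy copies, the bias and $\hat p>p$.

\begin{lemma}\label{lem:drift}
Let $\zeta>0$. If $H$ is large enough and then $\xi$ is close enough to $1$, the drift of $\phi$ is at most
\[
-2p(y-v)^2V-yV\,\E_i\big[G_i(\hat p,m,2py)+(\hat p-p)s_iL_i\big]+gV+\zeta\dmax .
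\]
When $V=0$, only the last term is present.
\end{lemma}

\begin{proof}
Call a transition \emph{relevant} if it deletes a tracked copy or is a primary move of one. Other transitions cannot increase $\phi$, and we count them as zero. Relevant transitions have total rate $O(\Delta)$ and change $\phi$ by at most $7\dmax$. After summing over the deletions outside $T$, the bias multiplies their rates by factors between $\xi^{-\Delta}$ and $\exp((\xi-1)\Delta H^2)$. So we may drop the bias and the factor $1+2/H$ at a cost of $\zeta\dmax/2$.

Consider a move of $h$ that is not a primary move of a tracked copy. Let $q_i$ be its deletion probabilities and let $b_h=\min\{b,d_h\}$. If it lowers $y$ by $y'$ and $V$ by $V'$, then $\phi$ grows by at most $y'b_h-aV'-2py'V+2py'V'$. Using independence and $2q_iq_{i'}\le q_i^2+q_{i'}^2$, the expected growth is at most
\begin{equation}\label{eq:outside}
g\sum_{i\in T}q_i\big[b_h-ad_i-2pV+pq_i(V+yd_i)\big]+g^2\sum_{i\in T}q_id_i .
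\end{equation}
Summed over all moves with their rates, the last term is at most $gV$. We omit it from now on.

After a primary move of $h\in T$, the new potential is at most $d_h-g\sum_i(d_h-ad_i)_+$, where $i$ ranges over the undeleted copies of $T$. For a light $h\in T$, the expected growth is therefore at most
\begin{equation}\label{eq:inside}
d_h-\phi-g\sum_{i\in T}(1-q_{hi})(d_h-ad_i)_+ .
\end{equation}

Heavy copies obey the same bounds. A secondary move has $N_h$ times the rate and uses $q_i=q_{hi}/N_h$. For $h\notin T$, this only decreases the quadratic term of~\eqref{eq:outside}. For $h\in T$, the bracket in~\eqref{eq:outside} is at most $(d_h-ad_i)_++\dmax/H$. Adding the primary move of $h$ gives~\eqref{eq:inside} up to an error of $\dmax/H$. So, at a further cost of $\zeta\dmax/2$, we may treat all copies as light.

For $i\in T$, the first part of~\eqref{eq:kernel} gives
\begin{align*}
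g\sum_{h\notin T}q_{hi}b_h&\le(1-y\rho_i)\min\{b,\ d_i+r_i(1-\hat ps_i)\}\\
&\le(1-y)b+y(1-\rho_i)\big(d_i+r_i(1-\hat ps_i)\big).
\end{align*}
If $V=0$, then $(1-\rho_i)r_i=0$ by~\eqref{eq:kernel}. In that case~\eqref{eq:outside} and~\eqref{eq:inside} contribute at most $y(1-y)b$ and $-y(1-y)b$, and we are done.

Otherwise let $x=2py$ and $W_i=mD_i+(1-s_i/2)xL_i$, so that $\E_iW_i=m+2x-py\,\E_i[s_iL_i]$. The copies outside $T$ contribute at most
\begin{align*}
&y(1-y)b+V\,\E_i\big[y(1-\rho_i)(D_i+(1-\hat ps_i)R_i)-(1-y\rho_i)(D_i+W_i)\big]\\
&\quad=y(1-y)b+V(y-1-m-2x)+yV\,\E_i\big[ps_iL_i+(1-\hat ps_i)(1-\rho_i)R_i+\rho_iW_i\big].
\end{align*}
The copies in $T$ contribute at most
\[
V-yaV-y(1-y)b-yV\,\E_{i,h}\big[(1-q_{hi})(D_h-aD_i)_+\big].
\]
The passage of time contributes $-vA''(v)(y-v)V$. Since $\E_iL_i=2$, the three contributions sum to
\[
V\big[3y-m-2x-ya-vA''(v)(y-v)\big]-yV\,\E_i\big[G_i(\hat p,m,x)+(\hat p-p)s_iL_i\big].
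\]
The first bracket is a quadratic in $y$ with leading coefficient $-2p$. By~\eqref{eq:ode} and its derivative, it has a double root at $y=v$. So it equals $-2p(y-v)^2$.
\end{proof}

\begin{lemma}\label{lem:compare}
\begin{enumerate}
\item[(a)] Let $v,y\in(0,1]$, and let $p,m$ be the values at $v$. Every $p$-admissible configuration satisfies $\E_iG_i(p,m,2py)\ge-2p(y-v)^2/y$.
\item[(b)] If $(p',m',x')$ is within a sufficiently small distance $\delta'$ of $(1-\frac2e,\ \frac6e-2,\ 2-\frac4e)$, then every $p'$-admissible configuration satisfies $\E_iG_i(p',m',x')\ge-O(\delta'^2)$.
\end{enumerate}
\end{lemma}

The point in (b) is the value of $(p,m,2p)$ at $v=1$. We postpone the proof and first show how crowding enters. Assume $C>0$, since otherwise $\dmax=0$ and the cost of $j$ is zero.

\begin{lemma}\label{lem:thin}
If $j$ is not crowded, then in every state with $V>0$,
\[
M\,yV\,\E_i[\rho_i+s_i]\ \ge\ \Xi:=yV-\frac{3V^2}{(3+\eta)C}.
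\]
\end{lemma}

\begin{proof}
Let $b^*=(3+\eta)C$ and $i\in T$. Suppose $d_i+r_i\le b^*$. Then every $h$ with $q_{hi}>0$ lies in $B(j,b^*)$, which has mass less than $M$. By Cauchy--Schwarz,
\[
1=\Big(g\sum_hq_{hi}\Big)^2\le M\,g\sum_hq_{hi}^2\le M(\rho_i+s_i).
\]
Suppose instead that $r_i>b^*-d_i$. Then $\Gamma_i\ge0$ gives $(1-\rho_i)(b^*-d_i)\le d_i+\bar d$. In both cases $b^*-2d_i-\bar d\le Mb^*(\rho_i+s_i)$. Average over $i$ and multiply by $yV/b^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uncrowded}]
Lemma~\ref{lem:count} bounds $|S|$. For the cost, choose $\tmax$ with $5\Delta e^{-\tmax/2}\le\eps$, and let $\zeta=\eps/(\Delta\tmax)$.

For $t\ge\delta$ we have $\hat p\le p$. So the configuration is $p$-admissible and $G_i(\hat p,m,2py)\ge G_i(p,m,2py)$. By Lemmas~\ref{lem:drift} and~\ref{lem:compare}(a), the drift is at most $3\eps V+\zeta\dmax$.

For $t<\delta$ we have $G_i(\hat p,m,2py)\ge G_i(\hat p,m,2p+\delta)+\delta\rho_i/2$ and $(\hat p-p)s_iL_i\ge\delta s_i$. Lemma~\ref{lem:compare}(b) applies with $\delta'=O(\delta)$. So, for an absolute constant $K$, the drift is at most
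\begin{equation}\label{eq:window}
K\delta^2C-\frac\delta2\,yV\,\E_i[\rho_i+s_i]+\eps V+\zeta\dmax .
\end{equation}

While the process runs, each tracked copy leaves $T$ at a rate between $1/2$ and $3$. Thus, counting only runs that have not stopped, $\E[V]\le e^{-t/2}C$ and $\E[y]\le e^{-t/2}$ at time $t$. If the process stops early, the last step gives $j$ an expected cost of at most $V+(1-y)b=\phi-(a-1)V$. If it reaches $\tmax$, the cost is at most $b\le\phi+5y\dmax$. Integrating the drift, we obtain
\[
\E[d(j,S)]\le\alpha C+K\delta^3C+6\eps C+\eps C+\eps C .
\]

This bound does not use the negative term in~\eqref{eq:window} or the saving $(a-1)V$. Let $j$ be uncrowded, and freeze $y$ and $V$ after an early stop. By Lemma~\ref{lem:thin}, we save at rate at least $\frac\delta{2M}\Xi$ while the process runs during $[0,\delta]$. If it stops early, the saving $(a-1)V\ge yV/2$ covers this rate for the rest of the interval. Since $V\le C$,
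\[
\Xi\ge V\Big(y-\frac3{3+\eta}\Big)\ge\frac\eta4V-(1-y)C .
\]
We have $\E[V]\ge(1-3t)C$ and $\E[1-y]\le3t$. So $\E[\Xi]\ge\eta C/8$ for $t\le\delta\le\eta/32$. The total saving is at least $\eta\delta^2C/(16M)$.
\end{proof}

\subsection{Simplifying distances}\label{sec:dist}

We now eliminate the configuration from Lemma~\ref{lem:compare}. In this subsection $p\in(0,1/2]$ and $m,x\ge0$ are arbitrary numbers with
\begin{equation}\label{eq:params}
m+x\le1,\qquad pm\le(\tfrac12-p)x .
\end{equation}
Put $\beta=1-m-x$ and $a=2-\beta$. For $q,c\in[0,1]$ define
\[
\kappa(q)=\frac{(1-p)q}{1-pq},\qquad\lambda=\frac{2\sqrt{1-p}}{1+\sqrt{1-p}},\qquad\omega(c)=\frac{\big(\sqrt c-\sqrt{1-p}\big)_+^2}p .
\]
Elementary calculus gives $\lambda=\min_q[\kappa(q)+1-q]$ and $\omega(c)=\max_q[cq-\kappa(q)]$. Since $-\kappa(q)$ is convex and nondecreasing in $p$, the number $\lambda$ is concave in $p$, and $\omega$ is convex and nondecreasing in $(c,p)$.

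Let $\tau=0.53$, and put
\begin{gather*}
\psi=x-\beta\tau,\qquad z=\min\{\lambda-x,\ (1-p)\lambda-x/2\},\qquad\Psi(\Theta)=\max\{0,\ \psi\Theta,\ \psi-\tau(1-\Theta)\},\\
\Lambda_1=\max\{0,\ a\tau-\lambda,\ x+(p-\beta)\tau-\lambda\},\qquad\Lambda_2=\max_{0\le\Theta\le1}\big[(1-\Theta)\Psi(\Theta)-z\Theta\big],\\
\Def(x)=\max\{\Lambda_1,\Lambda_2\}+\omega(1-\beta)+\omega(x).
\end{gather*}
For fixed $p$ and $m$, the function $\Def$ is convex in $x$.

\begin{lemma}\label{lem:def}
Every $p$-admissible configuration satisfies $\E_iG_i(p,m,x)\ge-\Def(x)$.
\end{lemma}

\begin{proof}
Fix $i$ and drop the subscript. Let $W=mD+xL=x+(1-\beta)D\le L$. The quantity $G$ is affine in $s$. Denote its values at $s=0$ and $s=1$ by $G^0$ and $G^1$. By~\eqref{eq:params},
\begin{equation}\label{eq:s}
G^1\ge(1-p)G^0+\rho\big[(\tfrac12-p)xL-pmD\big]\ge(1-p)G^0+\rho(\tfrac12-p)x .
\end{equation}
Write $q=q_{hi}$ and $u_h=D+D_h-(1-q)R-qW$. Then $G^0=\E_h[u_h+(1-q)(D_h-aD)_+]$. We bound this in two ways.

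\emph{A bound for small $D$.} Admissibility gives $u_h\ge\kappa(q)(D+D_h)-qW$. Using $\kappa(q)\ge(1-p)q$,
\[
u_h+(1-q)(D_h-aD)\ge\lambda D_h-q\big(x+(p-\beta)D\big)-(1-q)aD .
\]
Average over $h$ and use~\eqref{eq:s}. We find that $G$ is at least the minimum of
\[
\lambda-x-(p-\beta)D,\qquad\lambda-aD,\qquad(1-p)\big(\lambda-x-(p-\beta)D\big)+(\tfrac12-p)x,\qquad(1-p)(\lambda-aD).
\]
Each of these affine functions of $D$ is at least $z$ at $D=0$ and at least $-\Lambda_1$ at $D=\tau$. With $\vartheta(D)=(1-D/\tau)_+$, we obtain
\begin{equation}\label{eq:near}
G\ge z\,\vartheta(D)-\Lambda_1(1-\vartheta(D))\qquad\text{for }D<\tau .
\end{equation}

\emph{A bound for large $D$.} We claim that
\begin{equation}\label{eq:far}
G\ge-\E_h(x-\beta D-D_h)_+-D\,\omega(1-\beta)-\omega(x).
\end{equation}
The right side is nonpositive, so by~\eqref{eq:s} it suffices to bound $\E_hu_h=(1-\rho)(L-R)+\rho(L-W)$. This is nonnegative if $R\le L$.

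Let $R>L$, and put $\nu=(W-(1-p)R)_+/(pR)\in[0,1]$. If $q<1$, let $e_h=D+D_h-R(1-pq)\ge0$. Then $u_h\ge e_h-\nu pqR$ and $D_h-1=R-L-pqR+e_h$, so
\[
u_h-\nu(D_h-1)\ge-\nu(R-L).
\]
If $q=1$, then $u_h=D_h-(x-\beta D)$. Considering $D_h\le1$ and $D_h>1$ separately gives
\[
u_h-\nu(D_h-1)\ge-(x-\beta D-D_h)_+ .
\]
The multiplier $\nu$ disappears from the left sides on averaging, as $\E_hD_h=1$. Finally, if $\nu>0$, the AM--GM inequality and the variational formula for $\omega$ give
\[
\nu(R-L)=\frac{W+(1-p)L-(1-p)R-WL/R}p\le L\,\omega(W/L)\le D\,\omega(1-\beta)+\omega(x).
\]
This proves~\eqref{eq:far}.

\emph{Combining the bounds.} Let $\Theta=\E_i\vartheta(D_i)$ and $f=\Pr_i[D_i<\tau]\ge\Theta$. For $D\ge\tau$,
\[
\E_h(x-\beta D-D_h)_+\le\E_h(\psi-D_h)_+\le\Psi(\Theta).
\]
Indeed, $(\psi-D_h)_+$ is at most $\psi_+\vartheta(D_h)$ if $\psi\le\tau$, and at most $\psi-\tau+\tau\vartheta(D_h)$ otherwise. Use~\eqref{eq:near} when $D_i<\tau$ and~\eqref{eq:far} when $D_i\ge\tau$. Then
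\[
\E_iG_i+\omega(1-\beta)+\omega(x)\ge z\Theta-(f-\Theta)\Lambda_1-(1-f)\Psi(\Theta)\ge z\Theta-(1-\Theta)\max\{\Lambda_1,\Psi(\Theta)\}.
\]
The last expression is at least $-\max\{\Lambda_1,\Lambda_2\}$, by the definition of $\Lambda_2$ and because $z\ge-\Lambda_2$.
\end{proof}

\subsection{Final simplifications}\label{sec:final}

\begin{proof}[Proof of Lemma~\ref{lem:compare}(b)]
At the given point, the inequalities~\eqref{eq:params} are strict and $\beta=p$. Also
\[
\lambda=0.9234\ldots,\qquad a\tau=0.9199\ldots,\qquad x=0.5284\ldots,\qquad\psi=0.3884\ldots,\qquad z=0.3949\ldots
\]
So $a\tau<\lambda$, $\ x+(p-\beta)\tau<\lambda$, $\ 0<\psi<\min\{z,\tau\}$ and $x<1-p$. These strict inequalities persist in a neighborhood, where they give $\Lambda_1=\Lambda_2=\omega(x)=0$. The remaining term of $\Def$ is $\omega(1-\beta)=O((p-\beta)^2)=O(\delta'^2)$.
\end{proof}

For part (a), let $p$ and $m$ be the values at $v$ again. Put $w=1-v$ and $x_0=4pv/(1+v)$. Condition~\eqref{eq:params} holds for $x\in[2pv,2p]$, since
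\[
m=2\int_0^1\big(1-(1+uv)e^{-uv}\big)du\le2\int_0^1uv(1-e^{-uv})\,du=(1-2p)v .
\]
By convexity, only two values of $x$ need to be checked.

\begin{lemma}\label{lem:numeric}
$\Def(x_0)=0$ and $\Def(2p)\le2pw^2$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:compare}(a)]
Let $x=2py$. If $x\le x_0$, then $\E_iG_i(p,m,x)\ge\E_iG_i(p,m,x_0)\ge0$. Otherwise, convexity of $\Def$ gives
\[
\Def(x)\le2pw^2\,\frac{x-x_0}{2p-x_0}=2p\big[(1-v^2)y-2v(1-v)\big]=2p\,\frac{(y-v)^2-v^2(1-y)^2}y .
\]
Now apply Lemma~\ref{lem:def}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:numeric}]
Let $c_n=\int_0^1u^ne^{-u}du$, so that $c_1=1-2/e$, $\ c_2=0.160602\ldots$ and $c_3=0.113928\ldots$ Let $a_1=1+m+2p$. Then
\[
p=\sum_{n\ge0}c_{n+1}\frac{w^n}{n!},\qquad\frac{da_1}{dw}=2w\,\frac{dp}{dw}.
\]
Hence $p$ and $a_1$ have nonnegative Taylor coefficients in $w$. So does $m$ from the quadratic term on, where its coefficients are $2((n-1)c_n-c_{n+1})/n!$. The coefficients of $2pv$ are negative from the linear term on. At $w=1$ we have $p=1/2$, $m=0$ and $a_1=2$. Truncating the series, or bounding the higher powers of $w$ by a lower one, gives for $0\le w\le1$:
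\begin{align*}
c_1+0.1606w+0.0569w^2\le p&\le c_1+0.1607w+0.0752w^2,\\
\alpha+0.16w^2\le a_1&\le\alpha+0.1607w^2+0.1037w^3,\\
m&\le\tfrac6e-2-0.3212w+0.114w^2,\\
x_0&\le2c_1+0.057w-0.178w^2,\\
\lambda\ge0.92343-0.403(p-c_1)&\ge0.9234-0.0648w-0.0304w^2 .
\end{align*}
For the fourth line, multiply by $1-w/2$ and use $x_0(1-w/2)=2pv\le2c_1-0.20727(w+w^2)$. For the fifth, use concavity in $p$ and check $p=c_1$ and $p=1/2$.

\emph{The value $x=x_0$.} Here $p-\beta=m+x+p-1\le-0.1035w+0.0112w^2\le0$. So both $\omega$ terms vanish. Also $a\tau\le\tau(2-p)\le\lambda$, by the linear bound on $\lambda$. As $x<0.54$, we get $\Lambda_1=0$, $\ z>0$ and $\psi<\tau$. Next, $(1-p)\lambda\ge0.6793-0.1961w-0.0814w^2$, and so
\begin{align*}
\psi-(\lambda-x)&=2.53x+0.53m-0.53-\lambda\le-0.0064+0.039w-0.359w^2<0,\\
\psi-\big((1-p)\lambda-\tfrac x2\big)&=2.03x+0.53m-0.53-(1-p)\lambda\le-0.0266+0.142w-0.219w^2<0 .
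\end{align*}
Thus $\psi\le z$ and $\Lambda_2=0$.

\emph{The value $x=2p$.} Here $a=a_1$, $\ z=\lambda-2p$, and
\[
0\le p-\beta=p+a_1-2\le0.1607w+0.2359w^2+0.1037w^3 .
\]
We first show that
\begin{equation}\label{eq:Lambda}
\max\{\Lambda_1,\Lambda_2\}\le(0.494+0.055w)w^2 .
\end{equation}
We use the inequality $c'w-c''\le c'^2w^2/(4c'')$ for $c''>0$. It gives~\eqref{eq:Lambda} for $\Lambda_1$, because
\begin{align*}
a\tau-\lambda&\le-0.0034+0.0648w+0.1156w^2+0.055w^3,\\
x+(p-\beta)\tau-\lambda&\le-0.3949+0.4714w+0.3059w^2+0.055w^3 .
\end{align*}
For $\Lambda_2$, note that $\psi=2p+\tau a_1-2\tau\ge0.388+0.32w$. There are two cases.
\begin{itemize}
\item If $\psi\le\tau$, then $w\le0.45$ and $\psi-z\le(0.708+0.45w)w$. So
\[
\Lambda_2\le\frac{(\psi-z)_+^2}{4\psi}\le\frac{(0.708+0.45w)^2}{4(0.388+0.32w)}\,w^2\le0.39w^2 .
\]
The last fraction is convex in $w$, so it suffices to check $w=0$ and $w=0.45$.
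\item If $\psi>\tau$, we use $2\tau-\psi-z=\tau(4-a_1)-\lambda\le0.296$. Then
\[
\Lambda_2\le\psi-\tau+\frac{(2\tau-\psi-z)_+^2}{4\tau}\le-0.1002+0.3214w+0.2356w^2+0.055w^3,
\]
which also gives~\eqref{eq:Lambda}.
\end{itemize}

Since $2p\ge0.528+0.321w+0.113w^2$, it remains to show that
\[
\Omega(w):=\omega(a_1-1)+\omega(2p)\ \le\ Q(w):=(0.034+0.266w+0.113w^2)w^2 .
\]
For $w\le0.35$ we have $3p<1$, so $\omega(2p)=0$. In this range
\[
\Omega(w)\le\frac{(p-\beta)^2}{4p(1-p)}\le\frac{(0.1607+0.273w)^2w^2}{0.777}\le Q(w).
\]
For $w\ge0.35$ we use that $\Omega$ and $Q$ are both convex. On each of the intervals $[0.35,0.55]$, $[0.55,0.75]$ and $[0.75,1]$, it suffices to compare $\Omega$ at the endpoints with a tangent of $Q$. We take the tangents at $0.45$, $0.65$ and $0.85$, respectively. The values are as follows.
\[
\begin{array}{l|cccc}
w&0.35&0.55&0.75&1\\\hline
p\text{ (rounded)}&0.32811&0.37254&0.42398&0.5\\
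a_1\text{ (rounded)}&1.75905&1.79925&1.86638&2\\
\Omega(w)\text{ is at most}&0.009&0.042&0.132&0.344\\
\text{the relevant tangents are at least}&0.012&0.057&0.155&0.383
\end{array}
\]
This proves the lemma, and completes the proofs of Theorems~\ref{thm:uncrowded} and~\ref{thm:main}.
\end{proof}

\end{document}
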